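\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{conjone}{Conjecture 1}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Continuity of the phase transition for finite-lifespan frog models\\
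via a directed gluing inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the finite-lifespan frog model dies out on its critical curve,
and that its survival probability is jointly continuous in density and
lifespan, on every transitive graph of superlinear polynomial growth and on
every unimodular transitive graph of exponential growth. This settles the
continuity conjecture of Angel, de la Riva, Hermon, and Shi on $\Z^d$ for all
$d\ge2$, and on the Cayley graphs of all finitely generated groups that do
not have intermediate growth. The main tool is a gluing inequality for
directed percolation. If a cluster is likely to reach a set, and each point
of that set carries a likely increasing event, then the cluster is likely to
reach a point whose event occurs. The bound is independent of the size of the
set, and its exponent can be taken arbitrarily close to one. On graphs of
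exponential growth it replaces the uniqueness of the infinite cluster, which
is not available for directed models.
\end{abstract}

\section{Introduction}

In the frog model, particles sleep on the vertices of a graph until a moving
particle finds them. When every particle has a limited time to move, the
resulting chain of activations can stop, and the model has a phase
transition between extinction and survival. Alves, Machado, and Popov
\cite{AMP} found this transition on lattices and trees. Angel, de la Riva,
Hermon, and Shi \cite{ADHS} proved that it is sharp on transitive graphs,
and M\"onch and Klippel \cite{MK} showed that the finite part of the phase
boundary is a locally bi-Lipschitz, strictly decreasing curve. These results
describe the curve and the two regions that it separates. Our subject is what
the process does on the curve itself.

Let $G=(V,E)$ be an infinite, connected, locally finite, transitive graph
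with a root $o$, and write $B(x,r)$ for its closed balls. Each vertex carries
an independent $\operatorname{Poisson}(\lambda)$ number of frogs, and those
at $o$ start awake. A frog that is awake follows a rate-one simple random
walk for time $t$ and wakes the frogs at every vertex that it visits. Let
$\theta(\lambda,t)$ be the probability that infinitely many vertices are
visited, and put
\[
 \lambda_c(t):=\sup\{\lambda\ge0:\theta(\lambda,t)=0\},\qquad
 t_c(\lambda):=\sup\{t\ge0:\theta(\lambda,t)=0\}.
\]
Both quantities are positive. They are infinite if $G$ has linear growth,
and otherwise $\lambda_c(t)<\infty$ \cite{ADHS,DGRSY}. Angel et al.\ made
the following conjecture \cite[Section~1.1]{ADHS}.

\begin{conjone}
On every transitive graph, the phase transition of the frog model is
continuous.
\end{conjone}

This is the analogue of the problem $\theta(p_c)=0$ for Bernoulli
percolation. Angel et al.\ single out $\Z^2$ as a first case of interest, and
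we know of no earlier proof even there. Our main result is the following.

\begin{theoremA}
Assume that
\begin{itemize}
\item[\textup{(a)}] $G$ has superlinear polynomial growth, or
\item[\textup{(b)}] $G$ is unimodular and has exponential growth.
\end{itemize}
Then $\theta$ is continuous on $(0,\infty)^2$. In particular,
$\theta(\lambda_c(t),t)=0$ for every $t>0$, and
$\theta(\lambda,t_c(\lambda))=0$ whenever $t_c(\lambda)<\infty$.
\end{theoremA}

Cayley graphs are unimodular. Theorem~A therefore settles Conjecture~1 for
every finitely generated group that does not have intermediate growth,
including all solvable, all linear, and all nonamenable groups. We do not
prove the conjecture in full. Graphs of intermediate growth and
nonunimodular graphs remain open in general.

For Bernoulli bond percolation, the corresponding problem has recently been
solved. Kozma and Nitzan \cite{KN} reduced the case of $\Z^d$ to a
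conjectured gluing inequality. A formally verified proof of the lattice
result is reported in \cite{Leder}, proofs of the inequality are given in
\cite{Gouere,Jorritsma,OpenAI}, and \cite{OpenAI} treats all
quasi-transitive graphs with $p_c<1$. Exponential growth had been treated
earlier by Hutchcroft \cite{Hutchcroft}, building on \cite{BLPS,Timar}.

These arguments use the symmetry of the connection relation, and activation
is not symmetric. This causes two difficulties. The Kozma--Nitzan inequality
is false for directed graphs, even up to a constant factor in the failure
probabilities (Remark~\ref{rem:false}). Moreover, Hutchcroft's argument needs
uniqueness of the infinite cluster on amenable graphs, and, as Angel et al.\
point out, the Burton--Keane proof of uniqueness does not apply to frogs.

Our substitute for both tools is an inequality that requires no ambient
graph. An \emph{arrow} on a countable set $V$ is a pair $e=(x,H)$ consisting
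of a \emph{source} $x\in V$ and a finite \emph{head} $H\subset V$. An
\emph{arrow system} is a countable family of arrows, possibly with
repetitions, in which each arrow $e$ is open independently with some
probability $p_e\in[0,1]$. The \emph{cluster} $\cC(X)$ of $X\subset V$ is the
smallest superset of $X$ that contains the head of every open arrow whose
source it contains.

\begin{theoremB}
There is a function $\alpha:(1,\infty)\to(0,1)$, with
$\alpha(c)\ge1-15/\log c$, for which the following holds. In an arrow system,
let $X\subset V$ be finite, let $A\subset V$, and let $(E_a)_{a\in A}$ be
increasing events with $\P(E_a)\ge1-\delta$. Put
$r:=\P(\cC(X)\cap A=\varnothing)$. Then, for every $c>1$,
\[
 \P\bigl(\text{there is no $a\in\cC(X)\cap A$ for which $E_a$ occurs}\bigr)
 \le\max\{c\delta,\ r^{\alpha(c)}\}.
\]
\end{theoremB}

The events $E_a$ may depend on the very arrows that lead to $A$, and they
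need not be connection events. Gluing with arbitrary increasing events was
proposed for bond percolation by Flammant \cite{Flammant}. The fact that
$\alpha(c)\to1$ is essential in case~(b), where the inequality is applied at
infinitely many scales.

The proof regards $B\mapsto-\log\P(\cC(X)\cap B=\varnothing)$ as a capacity.
By an inequality of van den Berg, H\"aggstr\"om, and Kahn \cite{BK,BHK}, this
capacity is submodular and its increments grow with $X$. We evaluate its
Lov\'asz extension \cite{Lovasz} at a function that measures how much each
event $E_a$ would help, and bound the result by an entropy, one arrow at a
time. The guiding example is Lyons's comparison between connection
probabilities and capacities on trees \cite{Lyons}.

We apply Theorem~B to a class of the rooted-range models of \cite{MK}.
Consider the arrows $(x,H)$ on $G$ for which $H$ is connected and contains
$x$. Call a function $\nu\ge0$ on these arrows \emph{admissible} if it is
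$\Aut(G)$-invariant, if $\sum_H\nu(o,H)<\infty$, and if every ball $B(o,m)$
is contained in some $H$ with $\nu(o,H)>0$. Under $\P_\nu$, each arrow $e$ is
open independently with probability $1-e^{-\nu(e)}$. Put
\[
 \theta(\nu):=\P_\nu(|\cC(o)|=\infty),\qquad
 \nu^{(n)}(x,H):=(1-1/n)\,\nu(x,H)\,\1_{\{|H|\le n\}}.
\]

\begin{theoremC}
Let $G$ satisfy \textup{(a)} or \textup{(b)}, and let $\nu$ be admissible.
Then $\theta(\nu^{(n)})\to\theta(\nu)$ as $n\to\infty$.
\end{theoremC}

Thus a surviving process still survives after its long trajectories have been
removed and the others slightly thinned. Besides Theorem~A, this covers
Poisson populations of frogs with random lifespans, such as the geometric
lifespans of \cite{AMP}.

Section~\ref{sec:gluing} proves Theorem~B, and Section~\ref{sec:seeds}
applies it to frogs whose trajectories cover a ball.
Sections~\ref{sec:exponential} and~\ref{sec:polynomial} show that survival
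withstands truncation in cases (b) and~(a), respectively.
Section~\ref{sec:continuity} deduces Theorems~C and~A.

\section{Arrow systems and the gluing inequality}
\label{sec:gluing}

For finite sets $X,B\subset V$, write
\[
 q(X,B):=\P(\cC(X)\cap B=\varnothing),\qquad v(X,B):=-\log q(X,B).
\]
The next lemma is the version for arrows of an inequality from
\cite{BK,BHK}, and the proof follows their method.

\begin{lemma}\label{lem:bhk}
For all finite $X,X',B,B'\subset V$,
\[
 q(X,B)\,q(X',B')\le q(X\cup X',B\cap B')\,q(X\cap X',B\cup B').
\]
\end{lemma}

\begin{proof}
By monotone approximation we may assume that there are finitely many arrows,
and we use induction on their number. Put $Z:=X\cap X'$.

Suppose that no arrow has its source in $Z$. If $Z$ meets $B\cup B'$, the
left side vanishes. Otherwise $q(Z,B\cup B')=1$, and Harris's inequality
bounds the left side by $q(X\cup X',B\cap B')$.

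Suppose instead that an arrow $(x,H)$, of probability $p$, has $x\in Z$. Let
$q'$ refer to the system without this arrow, and put $H_0:=\varnothing$,
$H_1:=H$, $w_0:=1-p$, and $w_1:=p$. For every $Y\ni x$ we have
$q(Y,\cdot)=\sum_iw_i\,q'(Y\cup H_i,\cdot)$. The induction hypothesis and
monotonicity give, for $i,j\in\{0,1\}$,
\[
 q'(X\cup H_i,B)\,q'(X'\cup H_j,B')
 \le q'(X\cup X'\cup H_{i\vee j},B\cap B')\,q'(Z\cup H_{i\wedge j},B\cup B').
\]
Since $w_iw_j=w_{i\vee j}w_{i\wedge j}$, the four functions theorem
\cite{AD} on $\{0,1\}$ completes the proof.
\end{proof}

Taking $B=B'$ or $X=X'$ shows that $v$ is submodular in each argument. Taking
$X\subset X'$ and $B\subset B'$ shows that, for $X\subset X'$,
\begin{equation}\label{eq:increments}
 B\longmapsto v(X',B)-v(X,B)\quad\text{is nondecreasing on }
 \{B:v(X,B)<\infty\}.
\end{equation}

Let $A$ be finite, and let $u:2^A\to[0,\infty]$ be nondecreasing with
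$u(\varnothing)=0$. Its \emph{Lov\'asz extension} is
\[
 \widehat u(\psi):=\int_0^\infty u(\{a:\psi(a)>s\})\di s,
 \qquad \psi:A\to[0,\infty).
\]
This is additive in $u$ and nondecreasing in $\psi$. If $u$ is finite and
submodular, then $\widehat u$ is convex \cite{Lovasz}.

Fix $0<\beta\le1/3$, and let $\kappa$ and $\Phi$ be the density and the
distribution function of a Gamma law:
\[
 \kappa(\sigma):=\tfrac12\beta^3\sigma^2e^{-\beta\sigma}\1_{\{\sigma>0\}},
 \qquad \Phi(\sigma):=\int_{-\infty}^\sigma\kappa(\tau)\di\tau.
\]
Write $D(p'\|p):=p'\log\frac{p'}p+(1-p')\log\frac{1-p'}{1-p}$.

\begin{lemma}\label{lem:entropy}
Let $p\in(0,1)$ and $d\ge0$. Put $\bar p:=pe^{-d}$ and
$p_\sigma:=\bar p\,\kappa(\sigma-d)/\kappa(\sigma)$ for $\sigma>0$. Then
$0\le p_\sigma\le p$, and
\[
 \int_0^\infty\kappa(\sigma)D(p_\sigma\|p)\di\sigma
 \le(1+3\beta^2)D(\bar p\|p).
\]
\end{lemma}

\begin{proof}
The first claim follows from
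$\kappa(\sigma-d)\le e^{\beta d}\kappa(\sigma)$. Since
$\int\kappa(\sigma)p_\sigma\di\sigma=\bar p$, the integral in the second
claim equals
$D(\bar p\|p)+\int\kappa(\sigma)D(p_\sigma\|\bar p)\di\sigma$. The bound
$D(p'\|\bar p)\le(p'-\bar p)^2/(\bar p(1-\bar p))$ gives
\[
 \int_0^\infty\kappa(\sigma)D(p_\sigma\|\bar p)\di\sigma
 \le\frac{\bar p}{1-\bar p}
 \left(e^{\beta d}\int_0^\infty\frac{\kappa(\tau)}{(1+d/\tau)^2}\di\tau
 -1\right).
\]
We have $(1+x)^{-2}\le1-2x+3x^2$ for $x\ge0$, and the means of $\tau^{-1}$
and $\tau^{-2}$ under $\kappa$ are $\beta/2$ and $\beta^2/2$. The bracket is
therefore at most
\[
 e^{\beta d}\bigl(1-\beta d+\tfrac32\beta^2d^2\bigr)-1
 \le\tfrac32\beta^2d^2e^{d/3}
 \le3\beta^2(e^d-1-d).
\]
The last step is Jensen's inequality for
$e^d-1-d=d^2\int_0^1(1-s)e^{sd}\di s$. Finally,
\[
 D(\bar p\|p)=\int_0^d\frac{\bar p(e^s-1)}{1-\bar pe^s}\di s
 \ge\frac{\bar p}{1-\bar p}(e^d-1-d).\qedhere
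\]
\end{proof}

\begin{proposition}\label{prop:gluing}
Consider a finite arrow system with all $p_e\in(0,1)$, and finite sets $X$
and $A$. Let $g$ and $(g_a)_{a\in A}$ be nonincreasing functions of the
configuration with values in $(0,1]$, and assume that $g\le g_a$ on
$\{a\in\cC(X)\}$. Put
\[
 q:=\E g,\qquad q_a:=\E g_a,\qquad
 \psi(a):=q\,\Phi\bigl(\log(q/q_a)\bigr),\qquad v:=v(X,\cdot).
\]
Then
\[
 \widehat v(\psi)\le(1+3\beta^2)\,q\log(1/q).
\]
\end{proposition}

\begin{proof}
We use induction on the number of arrows. For $a\in X$ we have $q\le q_a$ and
hence $\psi(a)=0$, so we may assume that $A\cap X=\varnothing$. If no arrow
has its source in $X$, then $v$ vanishes on subsets of $A$ and there is
nothing to prove.

Otherwise fix an arrow $e=(x,H)$ with $x\in X$, and put $p:=p_e$.
Conditioning on $e$ being closed or open gives the system without $e$,
started from $X$ or from $X\cup H$. Both cases satisfy the hypotheses. We
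mark their quantities with superscripts $0$ and $1$, respectively.

On subsets of $A$, the function $v^0$ is finite and submodular, and
$\Delta:=v^1-v^0$ is nondecreasing by \eqref{eq:increments}. Moreover,
\[
 v=v^0+J\circ\Delta,\qquad J(y):=-\log(1-p+pe^{-y}).
\]
The function $y\mapsto\Phi(\log(1/y))$ is convex on $(0,\infty)$. Indeed, its
derivative is $-\frac12\beta^3y^{\beta-1}\log^2y$ for $y<1$ and zero for
$y\ge1$. Hence $\psi(a)$ is a jointly convex function of $(q,q_a)$, and
$\psi\le(1-p)\psi^0+p\psi^1$. By convexity of $\widehat{v^0}$,
\begin{equation}\label{eq:step}
 \widehat v(\psi)\le(1-p)\widehat{v^0}(\psi^0)+p\,\widehat{v^1}(\psi^1)
 +\widehat{J\circ\Delta}(\psi)-p\,\widehat\Delta(\psi^1).
\end{equation}
All terms are finite: $J$ is bounded, and
$\widehat\Delta(\psi^1)\le\widehat{v^1}(\psi^1)<\infty$ by induction.

Put $d:=\log(q/q^1)\ge0$, and define $\bar p$ and $p_\sigma$ as in
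Lemma~\ref{lem:entropy}. Set
$\Delta_\sigma:=\Delta(\{a:\log(q/q_a)>\sigma\})$. Since $q_a^1\le q_a$, we
have $\psi^1(a)\ge q^1\Phi(\log(q/q_a)-d)$. Changing variables in the two
Lov\'asz extensions gives
\begin{align*}
 \widehat{J\circ\Delta}(\psi)
 &=q\int_0^\infty\kappa(\sigma)J(\Delta_\sigma)\di\sigma,\\
 p\,\widehat\Delta(\psi^1)
 &\ge pq^1\int_0^\infty\kappa(\sigma-d)\Delta_\sigma\di\sigma
 =q\int_0^\infty\kappa(\sigma)p_\sigma\Delta_\sigma\di\sigma.
\end{align*}
Jensen's inequality gives $J(y)\le p'y+D(p'\|p)$ for $p'\in[0,1]$ and
$y\in[0,\infty]$, with the convention $0\cdot\infty=0$. By
Lemma~\ref{lem:entropy}, the last two terms of \eqref{eq:step} thus sum to at
most $(1+3\beta^2)qD(\bar p\|p)$. Apply the induction hypothesis to the first
two terms. The proof is completed by the identity
\[
 (1-p)q^0\log\frac1{q^0}+pq^1\log\frac1{q^1}+qD(\bar p\|p)=q\log\frac1q,
\]
which holds because $\bar p=pq^1/q$ and $1-\bar p=(1-p)q^0/q$.
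\end{proof}

\begin{proof}[Proof of Theorem~B]
Put $L:=\log c$, $\beta:=\min\{1/3,L^{-1/2}\}$, and
$\alpha(c):=\Phi(L)/(1+3\beta^2)$. The second moment of $\kappa$ is
$12/\beta^2$, so for $L\ge9$ we have
$1-\alpha(c)\le12/(\beta L)^2+3\beta^2=15/L$. For $L<9$ this bound is
trivial.

In the setting of Proposition~\ref{prop:gluing}, if $q>c\max_aq_a$, then
$\psi\ge q\Phi(L)$ on $A$, and so $\Phi(L)v(A)\le(1+3\beta^2)\log(1/q)$. In
all cases, therefore,
\begin{equation}\label{eq:finite}
 q\le\max\bigl\{c\max\nolimits_aq_a,\ q(X,A)^{\alpha(c)}\bigr\}.
\end{equation}
By continuity, \eqref{eq:finite} also holds when $p_e$, $g$, and $g_a$ take
values in $[0,1]$.

Now exhaust the given arrows and the set $A$ by finite families
$\mathcal E_n$ and $A_n$. Let $\cC_n$ be the cluster of $X$ formed by the
arrows in $\mathcal E_n$. Given the states of these arrows, let $g_a$ be the
conditional probability of $E_a^c$, and let $g$ be the conditional
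probability that no $a\in\cC_n\cap A_n$ satisfies $E_a$. Then
\eqref{eq:finite} applies, and $\E g$ is at least the probability in the
theorem. Let $n\to\infty$.
\end{proof}

\begin{remark}\label{rem:false}
For undirected percolation and $E_a=\{a\leftrightarrow b\}$, the
Kozma--Nitzan inequality gives the bound $r+\delta$. No constant multiple of
this bound holds for arrows. Join $o$ to each of $N$ vertices $a$ with
probability $\mu/N$, and join each $a$ to $o$ with probability one and to $b$
with probability $1-\mu^{-1/2}$. Take $E_a=\{b\in\cC(a)\}$. As $N\to\infty$,
the failure probability tends to $q=e^{-\mu+\sqrt\mu}$, whereas
$r\to e^{-\mu}$ and $\delta\to q/\sqrt\mu$.
\end{remark}

\section{Frog models and seeds}
\label{sec:seeds}

From now on $\nu$ is admissible. We couple the models $\nu^{(n)}$ and $\nu$
using one uniform variable per arrow, so that the sets of open arrows
increase to that of $\nu$. If an increasing event is always witnessed by
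finitely many open arrows, its probability under $\P_{\nu^{(n)}}$ then
converges to its probability under $\P_\nu$.

For $\Lambda\subset V$, let $\cC_\Lambda(X)$ be the cluster formed by the
arrows with source in $\Lambda$. A vertex $y$ is an \emph{$m$-seed} if some
open arrow $(y,H)$ has $H\supset B(y,m)$. Under $\P_\nu$, distinct vertices
are $m$-seeds independently, with a common probability $s_m>0$.

\begin{lemma}\label{lem:seeds}
\begin{itemize}
\item[\textup{(i)}] Let $X$ be finite and $A\subset\Lambda\subset V$. The
$\P_\nu$-probability that $\cC_\Lambda(X)\cap A$ has at least $N$ vertices
but contains no $m$-seed is at most $(1-s_m)^N$. In particular, an infinite
cluster almost surely contains $m$-seeds for every $m$.
\item[\textup{(ii)}] If $\mu$ is $\nu$ or some $\nu^{(n)}$, and
$\theta(\mu)>0$, then $\P_\mu(|\cC(B(o,m))|<\infty)\to0$ as $m\to\infty$.
\end{itemize}
\end{lemma}

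\begin{proof}
Almost surely each vertex is the source of finitely many open arrows.
Breadth-first search therefore examines every vertex of
$\cC_\Lambda(X)\cap\Lambda$ at a finite time. Each newly examined vertex is
an $m$-seed with conditional probability $s_m$, which proves~(i). By
K\"onig's lemma, some vertex has an infinite cluster if and only if there is
an infinite self-avoiding activation path. This is a tail event, so it has
probability one when $\theta(\mu)>0$. This proves~(ii).
\end{proof}

\begin{corollary}\label{cor:gluing}
Let the arrows of $G$ be open independently, with arbitrary probabilities.
Let $X$ be finite, let $A\subset\Lambda\subset V$, and let $(E_y)_{y\in A}$
be increasing events of probability at least $1-\delta$. Let $r$ be the
probability that $\cC_\Lambda(X)\cap A$ contains no $m$-seed. Then, for every
$c>1$,
\[
 \P\bigl(\text{no $m$-seed $y\in\cC_\Lambda(X)\cap A$ satisfies $E_y$}\bigr)
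 \le\max\{c\delta,r^{\alpha(c)}\}.
\]
\end{corollary}

\begin{proof}
For each $y\in A$, add a new vertex $\hat y$ to the head of every arrow
$(y,H)$ with $H\supset B(y,m)$. Replace the heads of arrows with source
outside $\Lambda$ by the empty set. Apply Theorem~B to $\{\hat y:y\in A\}$.
\end{proof}

\section{Graphs of exponential growth}
\label{sec:exponential}

\begin{proposition}\label{prop:exponential}
Let $G$ be unimodular and of exponential growth. If $\theta(\nu)>0$, then
$\theta(\nu^{(n)})>0$ for some $n$.
\end{proposition}

The idea is to follow the probability that the cluster of a ball of radius
$\gamma\ell$ reaches volume of order $e^\ell$. Gluing lets us increase the
volume with little loss, and exponential growth lets us recover more than
this loss by increasing the radius.

Fix an arrow $e_o=(o,H)$ with $H\supset B(o,1)$ and $\nu(e_o)>0$. For each
$x$, let $e_x$ be the image of $e_o$ under an automorphism that takes $o$ to
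$x$. We work under $\P:=\P_{\nu^{(n)}}$ with $n\ge|H|$. The arrows $e_x$ then
have a common probability $p_0$, which is bounded away from zero uniformly in
$n$. No constant in this section depends on $n$.

For $0<h\le1$, add a ghost vertex $\gh$ and, for each $x\in V$, an arrow
$(x,\{\gh\})$ of probability $1-e^{-h}$. For finite $X\subset V$, put
\[
 F_h(X):=-\log\P(\gh\notin\cC(X))=-\log\E\,e^{-h|\cC(X)\cap V|}.
\]
This is finite, continuous in $h$, and nondecreasing in $X$. It is submodular
in $X$ by Lemma~\ref{lem:bhk}.

We shall explore the cluster of $X$ as follows. Repeatedly choose a uniform
vertex among those reached but not yet examined, and reveal all its arrows.
Stop when $\gh$ is reached or when no such vertex remains. The set $R$ of
examined vertices satisfies
\begin{equation}\label{eq:revealed}
 \E|R|\le(1-e^{-h})^{-1}\le2/h.
\end{equation}

\subsection*{Increasing the volume}

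The next proof combines Theorem~B with a local modification in the manner of
Aizenman and Grimmett \cite{AG} and with the square-root bound on pivotal
counts that goes back to Aizenman, Kesten, and Newman \cite{AKN}.

\begin{lemma}\label{lem:volume}
There is a constant $C\ge1$ such that, for all finite $X$, all $k\ge0$, all
$h,\eta\in(0,1]$, and all $c>1$,
\[
 e^{-F_h(X)}\le
 \max\bigl\{c\,e^{-F_h(B(o,k))},\ e^{-\alpha(c)F_\eta(X)}\bigr\}
 +C^{k+1}\eta\,h^{-1/2}.
\]
\end{lemma}

\begin{proof}
For each $y\in V$, add a vertex $\hat y$ and an \emph{extra} arrow
$(y,B(y,k)\cup\{\hat y\})$ of probability $1-e^{-s}$. Call the resulting law
$\P_s$, and put $\cD:=\{\gh\notin\cC(X)\}$. No vertex $\hat y$ is reached
exactly when all extra arrows at vertices of the original cluster are closed.
For $s=\eta$, this has probability $e^{-F_\eta(X)}$. Theorem~B, with the
events $E_{\hat y}:=\{\gh\in\cC(B(y,k))\}$, therefore bounds $\P_\eta(\cD)$
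by the maximum in the statement. It remains to show that
\begin{equation}\label{eq:sprinkle}
 \P_0(\cD)-\P_\eta(\cD)\le C^{k+1}\eta\,h^{-1/2}.
\end{equation}
By monotone convergence, it suffices to prove this when the extra arrows are
present at finitely many vertices only.

Russo's formula expresses $-\frac{\mathrm d}{\mathrm ds}\P_s(\cD)$ as the sum
over $y$ of the probability that $\cD$ holds but is destroyed by opening the
extra arrow at $y$. On this event, $y\in\cC(X)$ and $\gh\in\cC(z)$ for some
$z\in B(y,k)$. Fix a geodesic $y=x_0,\ldots,x_l=z$ for each such pair.
Opening $e_{x_0},\ldots,e_{x_{l-1}}$ also destroys $\cD$. Let $\Pi_x$ be the
event that $\cD$ holds but is destroyed by opening $e_x$. Then, for some
$j<l$, opening $e_{x_0},\ldots,e_{x_{j-1}}$ produces a configuration in
$\Pi_{x_j}$. For given $y,z,j$, this has probability at most
$p_0^{-j}\P_s(\Pi_{x_j})$. Each vertex lies on the geodesics of at most
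$|B(o,k)|^2$ pairs, so
\[
 -\frac{\mathrm d}{\mathrm ds}\P_s(\cD)
 \le|B(o,k)|^2p_0^{-k}\sum_{x\in V}\P_s(\Pi_x).
\]

Run the exploration under $\P_s$, ignoring the vertices $\hat y$, and put
$M:=\sum_{x\in R}(\1_{\{e_x\text{ open}\}}-p_0)$. The increments of $M$ are
martingale differences, so $\E_sM^2\le2/h$ by \eqref{eq:revealed}. The event
$\{x\in R\}$ does not depend on the state of $e_x$, and it holds whenever
$e_x$ is pivotal for $\cD$. Averaging over the state of $e_x$ in each summand
gives
\[
 p_0\sum_x\P_s(\Pi_x)=-\E_s[M\1_\cD]\le\sqrt{2/h}.
\]
Since $|B(o,k)|$ grows at most exponentially, \eqref{eq:sprinkle} follows.
\end{proof}

Write $F(r,s):=F_{e^{-s}}(B(o,r))$ and $\ell':=4\ell/3$. Fix $\gamma>0$ so
small that $C^{\gamma\ell'+1}\le e^{\ell/6}$ for all large $\ell$. Apply
Lemma~\ref{lem:volume} with $k=\gamma\ell'$, $\eta=e^{-\ell}$, and
$h=e^{-s}$. For large $\ell$, all $s\in[\ell,\ell']$, all $r\ge0$, and all
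$c>1$, we obtain
\begin{equation}\label{eq:volume}
 e^{-F(r,s)}\le
 \max\bigl\{c\,e^{-F(\gamma\ell',s)},\ e^{-\alpha(c)F(r,\ell)}\bigr\}
 +e^{-\ell/6}.
\end{equation}

\subsection*{Increasing the radius}

\begin{lemma}\label{lem:radius}
There is $\eps\in(0,1/6]$ such that, for all large $\ell$, all
$s\in[\ell,\ell']$, and all $K\in[2,\ell]$,
\[
 F(\gamma\ell,s)\ge K\quad\Longrightarrow\quad
 F(\gamma\ell',s)\ge(1+3\eps)K.
\]
\end{lemma}

\begin{proof}
Put $h:=e^{-s}$, $S_x:=B(x,\gamma\ell)$, and $u:=F_h(S_o)$. We may assume
that $u\le2K\le2s$. Let $R_o$ be the set examined by the exploration from
$S_o$. Let $R'_x$ be the set examined from $S_x$ in an independent
configuration. Use the first configuration at sources in $R_o$ and the second
elsewhere. The combined configuration has law $\P$, and it reproduces both
explorations when $R_o\cap R_x'=\varnothing$. Hence
\[
 e^{-F_h(S_o\cup S_x)}\le e^{-2u}+\P(R_o\cap R'_x\ne\varnothing).
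\]
Since $G$ is unimodular, the mass-transport principle
\cite[Chapter~8]{LP} gives $\sum_x\P(z\in R'_x)=\E|R_o|$ for every $z$. By
\eqref{eq:revealed},
\[
 \sum_x\P(R_o\cap R_x'\ne\varnothing)\le(\E|R_o|)^2\le4e^{2s}.
\]
By exponential growth, there is a constant $C'$ with
$|B(o,C'\ell)|\ge4e^{6s}$ for large $\ell$. Some $x\in B(o,C'\ell)$ therefore
has $\P(R_o\cap R'_x\ne\varnothing)\le e^{-4s}\le e^{-2u}$. For this $x$,
\[
 F_h(S_o\cup S_x)\ge2u-\log2\ge3u/2.
\]

There are a constant $I$ and vertices $o=x_0,\ldots,x_I=x$ whose consecutive
distances are at most $\gamma\ell/3$. Then
$S_{x_{i-1}}\cup S_{x_i}\subset B(x_{i-1},\gamma\ell')$. Submodularity and
transitivity give
\[
 \frac u2\le F_h\Bigl(\bigcup_{i=0}^IS_{x_i}\Bigr)-F_h(S_o)
 \le\sum_{i=1}^I\bigl(F_h(S_{x_{i-1}}\cup S_{x_i})-F_h(S_{x_{i-1}})\bigr)
 \le I\bigl(F(\gamma\ell',s)-u\bigr).
\]
Take $\eps:=1/(6I)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exponential}]
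Fix $c$ with $\alpha(c)\ge1-\eps/2$. Fix $K_0\ge200/\eps$ with
$e^{\eps K_0}\ge c$. We claim that, for large $\ell$ and
$K_0\le K\le\ell/12$,
\begin{equation}\label{eq:induction}
 F(\gamma\ell,\ell)\ge K\quad\Longrightarrow\quad
 F(\gamma\ell',\ell')\ge(1+\eps)K.
\end{equation}
Since $(1+3\eps)(1-\eps)\ge1+\eps$, by Lemma~\ref{lem:radius} it suffices to
show that $F(\gamma\ell,\ell')\ge(1-\eps)K$. If this fails, continuity gives
$s\in[\ell,\ell']$ with $F(\gamma\ell,s)=(1-\eps)K$. Then
$F(\gamma\ell',s)\ge(1+\eps)K$ by Lemma~\ref{lem:radius}, and
\eqref{eq:volume} with $r=\gamma\ell$ yields
\[
 e^{-(1-\eps)K}\le\max\{e^{-K},e^{-(1-\eps/2)K}\}+e^{-2K}
 \le2e^{-(1-\eps/2)K}.
\]
This contradicts $\eps K\ge200$, and proves \eqref{eq:induction}.

By Lemma~\ref{lem:seeds}(ii), we can choose a large $\ell_0\ge12K_0$ such
that $X:=B(o,\gamma\ell_0)$ has $\P_\nu(|\cC(X)|<\infty)<e^{-K_0}$. By
monotone convergence, $F(\gamma\ell_0,\ell_0)\ge K_0$ under $\P_{\nu^{(n)}}$
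for some large $n$, which we now fix. Put $\ell_i:=(4/3)^i\ell_0$ and
$K_i:=(1+\eps)^iK_0\le\ell_i/12$. Iterating \eqref{eq:induction} gives
$F(\gamma\ell_i,\ell_i)\ge K_i$ for every $i$.

It remains to return to the fixed set $X$. Put
$q_i:=e^{-F(\gamma\ell_0,\ell_i)}$. Apply \eqref{eq:volume} with
$r=\gamma\ell_0$, $\ell=\ell_i$, $s=\ell_{i+1}$, and with $e^{K_i/2}$ in
place of $c$. The corresponding exponent satisfies $\alpha\ge1-30/K_i$. We
also have $q^\alpha\le q+1-\alpha$ for $q,\alpha\in[0,1]$, by concavity. Thus
\[
 q_{i+1}\le q_i+\frac{30}{K_i}+2e^{-K_i/2}\le q_i+\frac{32}{K_i},
 \qquad
 \sup_iq_i\le e^{-K_0}+\frac{32(1+\eps)}{\eps K_0}<\frac12.
\]
As $i\to\infty$, $q_i$ converges to $\P_{\nu^{(n)}}(|\cC(X)|<\infty)$. Some
vertex of $X$ therefore has an infinite cluster with positive probability,
and $\theta(\nu^{(n)})>0$ by transitivity.
\end{proof}

\section{Graphs of polynomial growth}
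\label{sec:polynomial}

\begin{proposition}\label{prop:polynomial}
Let $G$ have superlinear polynomial growth. If $\theta(\nu)>0$, then
$\theta(\nu^{(n)})>0$ for some $n$.
\end{proposition}

The proof is a dynamic renormalisation in the tradition of Grimmett and
Marstrand \cite{GM}. We have no reflection symmetry, so we choose the shapes
of the blocks adaptively, as in \cite{BG,MT}. The use of conditional
probabilities to decide when an exploration may pause comes from \cite{KN}.
The closest construction is that of \cite{OpenAI}, which combines these ideas
for undirected percolation. Here seeds and Theorem~B take the place of
uniqueness and undirected gluing. We assume throughout that $\theta(\nu)>0$.

\subsection{Two moves}

By Trofimov's theorem \cite{Trofimov}, there is an $\Aut(G)$-invariant
partition of $V$ into finite blocks such that the group induced on the blocks
is finitely generated, is virtually nilpotent, and has finite stabilisers.
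Choose a torsion-free nilpotent subgroup of finite index. It is
quasi-isometric to $G$, so it is not virtually cyclic, and hence it maps onto
$\Z^2$. Let $\Gamma\le\Aut(G)$ be its preimage, and let
$\varphi:\Gamma\to\Z^2$ be the resulting surjection.

The group $\Gamma$ has finitely many orbits, and $\varphi$ vanishes on its
vertex stabilisers. After rescaling $\varphi$, we therefore obtain a map
$\pi:V\to\R^2$ with
\[
 \pi(o)=0,\qquad \pi(gx)=\pi(x)+\varphi(g)\quad(g\in\Gamma),\qquad
 |\pi(x)-\pi(y)|\le1\quad(x\sim y).
\]
Let $d_0$ be an integer such that every vertex is within distance $d_0$ of
the orbit $\Gamma o$.

\begin{lemma}\label{lem:moves}
For every $\delta>0$ there are integers $M,n$ and an invertible linear map
$T$ with the following property. Put $\rho:=T\circ\pi$ and
$\Lambda_x:=\{z:\|\rho(z)-\rho(x)\|_\infty\le25\}$. For every $x\in V$ and
either choice of sign, with $\P_{\nu^{(n)}}$-probability at least $1-\delta$,
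the set $\cC_{\Lambda_x}(B(x,M))$ contains an $M$-seed $y$ with
\[
 \|\rho(y)-\rho(x)-(1,\pm1)\|_\infty\le\tfrac12.
\]
\end{lemma}

\begin{proof}
We work under $\P_\nu$ until the last step. Put $\eps:=1/30$. Choose a finite
set $Z$ on the boundary of $[-1,1]^2$ such that the squares
$z+[-\eps,\eps]^2$, $z\in Z$, cover the \emph{shell}
$\{1\le\|(s,t)\|_\infty\le1+\eps/2\}$. We also require that those centred on
the horizontal sides cover the \emph{side shell}
$\{|s|\le1,\ 1\le|t|\le1+\eps/2\}$.

Choose $\zeta>0$ with $(3\zeta)^{1/|Z|}<\delta$. Choose $m$ such that
$S:=B(o,m)$ has an infinite cluster with probability at least $1-\zeta$. Put
$M:=m+d_0$, choose $N$ with $(1-s_M)^N\le\zeta$, and fix
\[
 h\ge\max\{3m,\ 6(N+1)/\eps,\ 360d_0\}.
\]

Let $w:=(0,h)$. For $u=(u',u'')$ with $|u'|\ge h$ and $|u''|\le2|u'|$, put
\[
 P(u):=\{su+tw:|s|,|t|\le1\}.
\]
This parallelogram contains the Euclidean disc of radius $h/3$ about the
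origin. In particular, it contains $\pi(S)$, and the coordinates $s,t$ of
$\pi$ change by at most $3/h$ along an edge. We use these coordinates to
transport $Z$ and the two shells to $P=P(u)$. Call $z\in\partial P$
\emph{accessible for $P$} if, with probability greater than $1-\delta$, the
cluster $\cC_{\pi^{-1}(2P)}(S)$ contains an $M$-seed in
$\pi^{-1}(z+\eps P)$.

\emph{Every $P$ has an accessible point.}
If $\cC(S)$ is infinite, it almost surely contains balls of every radius, so
it is not contained in $\pi^{-1}(2P)$. The same is then true of
$\cC_{\pi^{-1}(2P)}(S)$. This set is connected in $G$, so it has at least $N$
vertices over the shell. By Lemma~\ref{lem:seeds}(i), it contains an $M$-seed
over the shell with probability at least $1-2\zeta$. By Harris's inequality,
one of the points of $Z$ is accessible.

\emph{If $|u'|$ is large, there is an accessible point with $|t|=1$.}
The strip $\{|t|\le2\}$ has Euclidean width at most $4h$. Since
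$\varphi(\Gamma)$ spans $\R^2$, there is a radius $r_0$ such that no ball of
radius $r_0$ projects into any strip of that width. Choose a finite set
$\Lambda\supset S$ such that, with probability at least $1-2\zeta$, the
cluster of $S$ formed by arrows with heads in $\Lambda$ contains a ball of
radius $r_0$. For large $|u'|$, we have $\pi(\Lambda)\subset\{|s|\le1\}$.

On this event the cluster leaves $\{|t|\le2\}$, and it still does so if we
also restrict the sources to $\pi^{-1}(2P)$. Being connected and contained in
$\Lambda$, the restricted cluster has at least $N$ vertices over the side
shell. Thus $\cC_{\pi^{-1}(2P)}(S)$ contains an $M$-seed over the side shell
with probability at least $1-3\zeta$. Harris's inequality proves the claim.

\emph{Choice of the directions.}
Start with $P_0:=[-h,h]^2$. After possibly exchanging the coordinates of
$\pi$, it has an accessible point $u_0$ on a vertical side. Given $u_j$, put
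$P_{j+1}:=P(2u_j)$. Stop if $P_{j+1}$ has an accessible point $z=2su_j\pm w$
with $|s|\le1$. Otherwise choose an accessible point $u_{j+1}=\pm2u_j+tw$
with $|t|\le1$, and continue. The first coordinate of $u_j$ is $\pm2^jh$, and
its slope is at most $1+\frac12+\frac14+\cdots=2$ in absolute value. The
procedure is therefore well defined, and it stops by the preceding claim.

Suppose that it stops with $u_j$ and $z$. Define $T$ by $Tu_j=(1,1)$ and
$Tz=(1,-1)$. Then $\|Tw\|_\infty\le3$. Since $P_j\subset2P(u_j)$, both
$T(P_j)$ and $T(P_{j+1})$ lie in $[-12,12]^2$. So the two accessibility
events use sources with $\|\rho\|_\infty\le24$, and they produce seeds within
distance $12\eps=0.4$ of $(1,\pm1)$. These events have finite witnesses, so
their probabilities still exceed $1-\delta$ under $\P_{\nu^{(n)}}$ for large
$n$.

Finally, given $x$, choose $g\in\Gamma$ with $go\in B(x,d_0)$. Then
$gS\subset B(x,M)$ and $\|\rho(go)-\rho(x)\|_\infty\le36d_0/h\le0.1$.
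Translating the two events by $g$ proves the lemma.
\end{proof}

We now work under $\P_{\nu^{(n)}}$ with these parameters, and we write
$\rho=(\rho_1,\rho_2)$ and $\alpha:=\alpha(2)$. Let $f:\R\to\R$ be
$\frac13$-Lipschitz. Say that $y$ is \emph{near $f$} if
$|\rho_2(y)-f(\rho_1(y))|\le2$. An \emph{$f$-chain} of length $k$ is a
sequence $y_0,\ldots,y_k$ of vertices near $f$ such that, for $0\le i<k$,
\[
 y_{i+1}\text{ is an $M$-seed in }\cC_{\Lambda_{y_i}}(B(y_i,M)),\qquad
 \tfrac12\le\rho_1(y_{i+1})-\rho_1(y_i)\le\tfrac32.
\]

\begin{lemma}\label{lem:chain}
If $y_0$ is near $f$, there is an $f$-chain of length $k$ from $y_0$ with
probability at least $1-2^k\delta^\alpha$.
\end{lemma}

\begin{proof}
Let $\delta_k$ be the supremum of the failure probabilities, so that
$\delta_0=0$. From $y_0$, use the downward move of Lemma~\ref{lem:moves} if
$\rho(y_0)$ lies above the graph of $f$, and the upward move otherwise. Every
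possible endpoint $y$ is near $f$. Let $E_y$ be the event that there is an
$f$-chain of length $k$ from $y$. Corollary~\ref{cor:gluing} gives
$\delta_{k+1}\le\max\{2\delta_k,\delta^\alpha\}$.
\end{proof}

\subsection{The exploration}

\begin{proof}[Proof of Proposition~\ref{prop:polynomial}]
Fix $p<1$ above the critical probability of oriented site percolation on the
square lattice. Choose $\eta\in(0,1)$ and then an integer $K$ such that
\[
 2\bigl(\eta^\alpha+(1-\eta)^K\bigr)\le1-p.
\]
Put $k:=240K+500$, choose $\delta$ with $2^{k+1}\delta^\alpha\le\eta^\alpha$,
and apply Lemma~\ref{lem:moves}. Among the arrows at $o$ of positive
probability, choose one whose head contains $B(o,M)$, and make it open with
probability one. This preserves Lemma~\ref{lem:chain}, and it does not affect
whether survival has positive probability.

\emph{Geometry.}
For $(i,j)\in\Z^2$, the \emph{tile} in column $i$ and row $j$ is
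$\rho^{-1}(60(i,j)+[-30,30)^2)$, and its \emph{core} is
$\rho^{-1}(60(i,j)+[-2,2]^2)$. For integers $a\ge0$ and $b$ with $a+b$ even,
the \emph{brick} $(a,b)$ consists of the tiles with
\[
 a(K+4)<i\le(a+1)(K+4),\qquad j\in\{b,b+1\}.
\]
Distinct bricks are disjoint. The first four columns of a brick form its
\emph{junction}. The remaining $K$ tiles in each row form a \emph{tail}. The
upper tail leads along its row into the brick $(a+1,b+1)$, and the lower tail
leads into $(a+1,b-1)$. We regard the tile $(0,0)$ as a tail leading into the
brick $(0,0)$.

\emph{The procedure.}
Revealing a tile means revealing all arrows with source in it. Let $\cR$ be
the union of the tiles revealed so far. For an unrevealed tile $Q$, let
$\cA(\cR,Q)$ be the event that $\cC_{\cR\cup Q}(o)$ contains an $M$-seed in
the core of $Q$. Call $Q$ \emph{ready} if this event has conditional
probability at least $1-\eta$ given the revealed arrows. A ready tile stays
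ready when other tiles are revealed, because $\cA(\cR,Q)$ increases with
$\cR$ and depends only on the arrows in $\cR\cup Q$. Initially the tile
$(0,0)$ is ready.

We examine the brick $(0,0)$ first. We then proceed in order of increasing
$a$, examining each brick into which a tail of a good brick leads. At that
moment the brick is unrevealed. The incoming tail contains a ready tile
$Q^*$, and $Q^*$ and all later tiles of that tail are unrevealed. If there
are two such tails, we use one of them.

Reveal $Q^*$, the rest of the incoming tail, and the junction. Then go
through each of the two outgoing tails from left to right, stopping at the
first ready tile and revealing the tiles before it. The brick is \emph{good}
if the event $\cA(\cR,Q^*)$ occurred and both searches stop at a ready tile.

\emph{Each examined brick is good with conditional probability at least $p$.}
Condition on everything revealed before the examination, and fix one outgoing
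tail. Let $f$ follow the centre line of the incoming row up to the centre of
the first column of the junction. Let it follow the centre line of the
outgoing row from the centre of the fourth column onwards, and let it be
linear in between. Then $f$ is $\frac13$-Lipschitz.

An $f$-chain of length $k$ from the core of $Q^*$ visits the core of every
tile of the outgoing tail, since its horizontal steps lie in $[1/2,3/2]$.
Every source that it uses is within distance $25$, in the coordinates $\rho$,
of a vertex of the chain. Consequently, until it visits the core of a tile
$Q$ of that tail, it uses only sources in $Q^*$, the rest of the incoming
tail, the junction, and the outgoing tail up to and including $Q$.

For $y$ in the core of $Q^*$, let $E_y$ be the event that an $f$-chain from
$y$ ends in the core of the last tile of the outgoing tail. This increasing
event depends only on unrevealed arrows. By Lemma~\ref{lem:chain}, its
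conditional probability is at least $1-2^k\delta^\alpha$. Let $\mathcal G$ be
the event that $\cC_{\cR\cup Q^*}(o)$ contains an $M$-seed $y$ in the core of
$Q^*$ for which $E_y$ occurs. The conditional law of the arrows is a product
law, and $Q^*$ is ready. By Corollary~\ref{cor:gluing}, the conditional
probability of $\mathcal G^c$ is at most
\[
 \max\{2^{k+1}\delta^\alpha,\eta^\alpha\}=\eta^\alpha.
\]

On $\mathcal G$, the event $\cA(\cR,Q^*)$ occurs. Moreover, whenever a tile
$Q$ of this outgoing tail is revealed, the event $\cA(\cR',Q)$ occurs, where
$\cR'$ is the region revealed just before $Q$. Such a tile is revealed only
if it is not ready. The event $\cA(\cR',Q)$ then has conditional probability
less than $1-\eta$, and revealing $Q$ determines it. Hence the probability
that $\mathcal G$ occurs and all $K$ tiles of the tail are revealed is at
most $(1-\eta)^K$. A union bound over the two tails proves the claim.

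The good bricks therefore dominate the cluster of the origin in oriented site
percolation with parameter $p$. With positive probability there are
infinitely many of them. Each good brick supplies a vertex of $\cC(o)$ in its
own tile $Q^*$, so $\theta(\nu^{(n)})>0$.
\end{proof}

\section{Continuity and Conjecture~1}
\label{sec:continuity}

\begin{proof}[Proof of Theorem~C]
We have $\theta(\nu^{(n)})\le\theta(\nu)$, so we may assume that
$\theta(\nu)>0$. Propositions~\ref{prop:exponential}
and~\ref{prop:polynomial} give $n_0$ with $\theta(\nu^{(n_0)})>0$. By
Lemma~\ref{lem:seeds}(ii),
\[
 \delta_m:=\P_{\nu^{(n_0)}}\bigl(|\cC(B(o,m))|<\infty\bigr)\longrightarrow0.
\]
Let $r_{m,n}$ be the $\P_{\nu^{(n)}}$-probability that $\cC(o)$ contains no
$m$-seed. For $n\ge n_0$, apply Corollary~\ref{cor:gluing} with $A=\Lambda=V$
and $E_y:=\{|\cC(B(y,m))|=\infty\}$. This gives
\[
 1-\theta(\nu^{(n)})\le\max\{c\delta_m,\ r_{m,n}^{\alpha(c)}\}.
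\]
By Lemma~\ref{lem:seeds}(i), $\lim_nr_{m,n}\le1-\theta(\nu)$. Let
$n\to\infty$, then $m\to\infty$, and finally $c\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $\nu_{\lambda,t}(x,H)$ be $\lambda$ times the probability that a walk
from $x$ has range $H$ at time $t$. By Poisson thinning, the numbers of frogs
with given source and range are independent Poisson variables with these
means. Hence $\theta(\lambda,t)=\theta(\nu_{\lambda,t})$. The function
$\nu_{\lambda,t}$ is admissible, has total mass $\lambda$ at each source, and
depends continuously on $(\lambda,t)$ at each arrow.

For finite $S\ni o$, the event $\{\cC(o)=S\}$ is determined by the finitely
many arrows with heads in $S$ and by whether some arrow leaving $S$ is open.
Its probability is therefore continuous in $(\lambda,t)$. Summing over $S$
shows that $1-\theta$ is lower semicontinuous.

Now fix $(\lambda,t)$ and $n$. There are finitely many arrows $(o,H)$ with
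$|H|\le n$. Thus $\nu_{\lambda',t'}\ge\nu_{\lambda,t}^{(n)}$ for all
$(\lambda',t')$ close to $(\lambda,t)$, and
\[
 \liminf_{(\lambda',t')\to(\lambda,t)}\theta(\lambda',t')
 \ge\theta\bigl(\nu_{\lambda,t}^{(n)}\bigr).
\]
By Theorem~C, the right side tends to $\theta(\lambda,t)$. Hence $\theta$ is
continuous. It vanishes below the critical values, which are positive, and so
it vanishes at every finite critical value.
\end{proof}

\begin{remark}
Section~\ref{sec:polynomial} uses polynomial growth only to construct $\pi$.
Theorems~A and~C therefore hold on every transitive graph that admits such a
map, for instance on $G_0\times\Z^2$ for every transitive graph $G_0$.
Section~\ref{sec:exponential} uses exponential growth and unimodularity only
in Lemma~\ref{lem:radius}, to find two nearly independent explorations at
distance $O(\ell)$. We do not know how to replace this step on general graphs
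of intermediate growth or on nonunimodular graphs, which are the remaining
cases of Conjecture~1.
\end{remark}

\end{document}
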